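# The scaling limit of the chemical distance on random complex hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be the zero set of a Gaussian holomorphic section of the $d$-th power of a positive line bundle over a compact complex manifold $X$ of dimension $n\ge2$. We prove that, as $d\to\infty$, the length of the shortest path in $Z$ between two points is uniformly close to $\mu_n$ times their distance in $X$. The constant $\mu_n$ depends only on $n$, and $1<\mu_n\le \frac{2n}{2n-1}$. Hence $Z$ converges in the Gromov–Hausdorff sense to a dilated copy of $X$. In particular its diameter converges to $\mu_n\operatorname{diam}X$, which answers a question of Ancona and Gayet for hypersurfaces.

## 1 Introduction

This article is about the lengths of paths drawn on a random algebraic hypersurface. The statement we aim for has a well-known model in percolation, which we recall first.

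In supercritical Bernoulli percolation on $\mathbb Z^k$, the *chemical distance* between two vertices is the length of the shortest open path joining them. Antal and Pisztora [AP] showed that between connected vertices it is at most a constant times the Euclidean distance, with high probability. A first-order asymptotic is also known.

**Theorem 1.1** (Garet and Marchand [GM]). *For $p>p_c$ there is a norm $\mu_p$ such that, for every $\varepsilon>0$, the probability that $0$ and $x$ are connected and that their chemical distance differs from $\mu_p(x)$ by more than $\varepsilon|x|$ decays exponentially in $|x|$.*

A smooth random set has no smallest scale, so a path can be very long while staying in a unit box. Vernotte [Ve] overcame this for supercritical excursion sets of planar Gaussian fields, and bounded the chemical distance by the Euclidean one up to a logarithmic factor. He first builds a *global structure* of crossings, which survives a small perturbation of the field. He then bounds the cost of reaching this structure by a deterministic inequality: the chemical diameter of a component is at most twice the length of its boundary, and this length has good moments.

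We use this idea in complex algebraic geometry. A smooth hypersurface of degree $d$ in $\mathbb{CP}^n$ is connected and inherits a Riemannian metric. Following work of Feng and Schumacher [FS] on plane curves, Ancona and Gayet proved the following bound, in the general setting described below.

**Theorem 1.2** (Ancona and Gayet [AG1]). *Every smooth hypersurface of degree $d$ has intrinsic diameter at most $Cd^3$.*

They also bound the systole and the curvature of a random hypersurface, and in [AG2] the Cheeger constant of a random curve. In [AG1] they ask for the law of the diameter. For comparison, a Weil–Petersson random hyperbolic surface of genus $g$ has diameter of order $\log g$ [Mi]. We determine the limit of the diameter, and of the whole metric space.

### 1.1 Setting and main result

Let $X$ be a compact connected complex manifold of dimension $n\ge2$, and let $(L,h)$ be a positive Hermitian line bundle on $X$. We give $X$ the Kähler metric $g$ with form $\frac i2\partial\bar\partial\varphi$, where $|e|_h^2=e^{-\varphi}$ for a local holomorphic frame $e$. Let $s$ be a standard complex Gaussian vector of $H^0(X,L^d)$ for the $L^2$ product, and let $Z=Z_d$ be its zero set. For large $d$ it is almost surely smooth, by Bertini's theorem.

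The main example is $X=\mathbb{CP}^n$ with $L=\mathcal O(1)$. There $g$ is the Fubini–Study metric of diameter $\pi/2$, and $s$ is the complex Kostlan polynomial of degree $d$.

**Definition 1.3.** For $y,y'\in Z$, the *chemical distance* $\operatorname{chem}_Z(y,y')$ is the infimum of the lengths of paths in $Z$ from $y$ to $y'$. We write $\operatorname{dist}$ for the distance in $X$.

**Theorem 1.4.** *For each $n\ge2$ there is a constant $\mu_n$, with*
$$1<\mu_n\le\frac{2n}{2n-1},$$
*such that the following holds for every $(X,L,h)$ of dimension $n$ and every $\varepsilon>0$. There is $c>0$ such that for all large $d$, with probability at least $1-\exp(-cd^{1/(8n)})$, every point of $X$ is within distance $\varepsilon$ of $Z$ and*
$$\sup_{y,y'\in Z}\big|\operatorname{chem}_Z(y,y')-\mu_n\operatorname{dist}(y,y')\big|\le\varepsilon .$$

The Borel–Cantelli lemma gives the following consequence.

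**Corollary 1.5.** *Almost surely, in any coupling of the degrees, $(Z_d,\operatorname{chem}_{Z_d})$ converges in the Gromov–Hausdorff sense to $(X,\mu_n\operatorname{dist})$. In particular the diameter of $Z_d$ converges to $\mu_n\operatorname{diam}X$.*

*Remark.* A random plane curve is a real surface, but its scaling limit is four-dimensional. Its diameter converges to a number in $(\pi/2,2\pi/3]$.

The constant comes from a flat model, the complex Bargmann–Fock field
$$F(z)=\sum_{\alpha\in\mathbb N^n}\xi_\alpha\frac{z^\alpha}{\sqrt{\alpha!}},\qquad z\in\mathbb C^n,$$
where the $\xi_\alpha$ are independent standard complex Gaussians. Its covariance is $e^{z\cdot\bar w}$. We write $Z(f)$ for the zero set of a function $f$, and $B_R$ for the ball of radius $R$ about $0$ in $\mathbb C^n$.

**Theorem 1.6.** *There is $\mu_n\in[1,\frac{2n}{2n-1}]$ such that, in $L^2$,*
$$\frac1T\sup_{y,y'\in Z(F)\cap B_T}\big|\operatorname{chem}_{Z(F)}(y,y')-\mu_n|y-y'|\big|\xrightarrow[T\to\infty]{}0 .$$

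### 1.2 Comments on Theorem 1.4 and plan of the proof

The equidistribution of $Z$ in $X$ has been known since Shiffman and Zelditch [SZ]. It does not control the chemical distance, since two sheets of $Z$ could run side by side without meeting. Moreover, connection events for a complex zero set are not monotone, so crossing estimates and sprinkling are not available.

We keep the two-part scheme of [Ve]. In Section 2 we build the global structure. It consists of balls in which $Z$ is a small perturbation of a typical flat zero set, and we show that the other balls are rare along every path. In Section 3 we control the chemical distance locally. The counterpart of Vernotte's inequality is Lemma 3.1, which bounds the chemical diameter of a component by the volume of the hypersurface. We also need nearby sheets to belong to the same component, and this is Lemma 3.2. Together they give Theorem 1.6. Section 4 proves Theorem 1.4 and ends with the postponed proof of Lemma 3.2.

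Several tools are borrowed. The block argument follows [AP] and [GM]. Splitting a Gaussian field into a near and a far part is standard [NSV, MV], as is the stability of transverse zero sets [NS]. Lemma 3.2 is a quantitative local form of the classical cohomological proof that an ample divisor is connected. It uses the Cauchy transform as in Ehrenpreis's proof of Hartogs' theorem [Hö, Section 2.3].

*Remark.* We do not compute $\mu_n$, we obtain no rate of convergence, and we do not treat higher codimension.

## 2 Building the global structure

From now on, all lengths and volumes in $X$ are measured in the rescaled metric $d\cdot g$. In this section we take Theorem 1.6 for granted and write $\mu=\mu_n\le2$. Its proof in Section 3 does not use Section 2.3.

### 2.1 Rescaling the section

At each $x\in X$ choose holomorphic coordinates $\zeta$ centred at $x$, and a frame $e$, such that $\varphi=|\zeta|^2+O(|\zeta|^3)$, with bounds uniform in $x$. Put $z=\sqrt d\,\zeta$. This chart covers a ball of radius $c\sqrt d$, on which the metric is within a factor $2$ of the Euclidean one. On each fixed ball, the metric converges to the Euclidean metric and $|e^{\otimes d}|^2$ converges to $e^{-|z|^2}$, uniformly in $x$. For a section $t$ of $L^d$ we write $t=t^x(z)\,e^{\otimes d}$.

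Let $\Pi$ be the orthogonal projection of $L^2(X,L^d)$ onto $H^0(X,L^d)$. Multiplying $s$ by a constant, we may take $s=\pi^{n/2}\Pi W$, where $W$ is a complex white noise on $L^2(X,L^d)$. We use two known properties of the kernel of $\Pi$.

**Proposition 2.1** ([MM, Theorem 1] and [BSZ, Theorem 3.1]).

1. *There are $c,C>0$ such that $|\Pi(x,y)|\le Ce^{-c\operatorname{dist}(x,y)}$ for all large $d$.*
2. *The covariance of $s^x$ converges to $e^{z\cdot\bar w}$, locally uniformly in $(z,w)$ and uniformly in $x$.*

By the second point and Montel's theorem, $s^{x_d}$ converges in law to $F$, for uniform convergence on compact sets, along any sequence $(x_d)$.

### 2.2 Regular functions

For a holomorphic function $f$ and $w\in\mathbb C^n$, set
$$f_w(z)=f(z+w)\,e^{-z\cdot\bar w-|w|^2/2}.$$
Then $|f_w(0)|=|f(w)|e^{-|w|^2/2}$, and $(f_w)_{w'}$ equals $f_{w+w'}$ times a constant of modulus one. The field $F_w$ has the law of $F$. So the law of $Z(F)$ is invariant under translations, as well as under $U(n)$.

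**Definition 2.2.** The function $f$ is *$M$-regular* on a ball if, for every $w$ in the ball and every unit vector $v$,
$$|f_w(0)|\le M,\qquad |f_w(0)|+|df_w(0)|\ge\frac1M,\qquad \sum_{j=0}^{2n}|\partial_v^jf_w(0)|\ge\frac1M .$$

**Lemma 2.3.** *For $R,M\ge1$, the probability that $F$ is not $M$-regular on $B_R$ is at most $CR^{2n}/M$.*

*Proof.* Put $M_1=M^{1/(4n)}$. The supremum of $|F_w(0)|$ over a unit ball has all moments, by the mean value inequality. So it is at most $M_1$ on all of $B_{R+3}$, except with probability $CR^{2n}/M$. On that event, Cauchy's estimates show that the last two quantities in Definition 2.2 are $CM_1$-Lipschitz in $(w,v)$ for $w\in B_{R+1}$.

If the second condition fails at a point, the corresponding quantity is at most $C/M$ on a ball of radius $(MM_1)^{-1}$. The vector $(F_w(0),dF_w(0))$ is a standard Gaussian of $\mathbb C^{n+1}$. So the expected volume of the set of such $w\in B_{R+1}$ is at most $CR^{2n}M^{-2n-2}$. By Markov's inequality, failure has probability at most $CR^{2n}M^{-2}M_1^{2n}$.

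For the third condition, $(w,v)$ ranges over a manifold of real dimension $4n-1$. The $2n+1$ derivatives are independent complex Gaussians of variances $j!$. The same argument gives the bound $CR^{2n}M^{-3}M_1^{4n-1}$. ∎

In particular $Z(F)$ is almost surely smooth.

**Lemma 2.4.** *Let $f$ be $M$-regular on $B_R$, with $M$ large, and let $w\in B_{R-2}$.*

1. *If $f(w)=0$, every zero within distance $M^{-3}$ of $w$ is joined to $w$ in $Z(f)\cap B(w,1)$.*
2. *If $|f_w(0)|\le M^{-6}$, there is a zero within distance $M^{-4}$ of $w$.*
3. *If $\rho=4\sqrt{\log M}$ and $|w|+\rho<R-2$, there is a zero within distance $\rho+1$ of $w$.*

*Proof.* The first two derivatives of $f_w$ are at most $CM$ on $B_1$. If $|f_w(0)|\le M^{-6}$, then $|df_w(0)|\ge1/(2M)$. By the implicit function theorem, in a cylinder of size $2M^{-3}$ about $0$ the zero set of $f_w$ is a graph over a ball of $\ker df_w(0)$. This graph passes within $CM^{-5}$ of $0$. This gives the first two points.

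Suppose the third point fails. By the second, $|f_w(z)|\ge M^{-6}e^{|z|^2/2}$ for $|z|\le\rho$. The maximum principle for $1/f_w$ gives $|f_w(0)|\ge M^{-6}e^{\rho^2/2}=M^2$, a contradiction. ∎

### 2.3 Good points

Fix $\varepsilon\in(0,\frac12]$. The following notion also depends on a scale $T$ and a number $\eta\in(0,1]$.

**Definition 2.5.** A point $x\in X$ is *good* if the three conditions below hold, and *bad* otherwise.

- **(G1)** Every point of $B(x,5T)$ is within distance $\varepsilon T$ of $Z$.
- **(G2)** For $y,y'\in Z\cap B(x,5T)$, we have $|\operatorname{chem}_Z(y,y')-\mu\operatorname{dist}(y,y')|\le\varepsilon T$.
- **(G3)** If moreover $\operatorname{dist}(y,y')=T$, then $\operatorname{chem}_Z(y,y')\ge(1+\eta)T$.

Put $M=T^{2n+1}$ and $\delta=M^{-10}$. Let $\mathcal A$ be the set of entire functions $f$ that are $M$-regular on $B_{100T}$ and satisfy
$$\big|\operatorname{chem}_{Z(f)}(y,y')-\mu|y-y'|\big|\le\varepsilon T/2\qquad\text{for all }y,y'\in Z(f)\cap B_{7T}.$$
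By Lemma 2.3 and Theorem 1.6, $\mathbb P[F\in\mathcal A]\to1$ as $T\to\infty$.

For $f$ holomorphic on $B_{101T}$, let $\|f\|_T=\sup_{w\in B_{100T}}|f_w(0)|$. Let $\mathcal U(t)$ be the open $t$-neighbourhood of $\mathcal A$ for this norm.

**Lemma 2.6.** *For every large $T$ there is $\eta\in(0,1]$ such that, for all large $d$ and all $x$, the condition $s^x\in\mathcal U(\delta)$ implies that $x$ is good.*

*Proof.* Write $f'=s^x$, and choose $f\in\mathcal A$ with $\|f'-f\|_T<\delta$. Let $f^t=f+t(f'-f)$ for $t\in[0,1]$. On $Z(f^t)$ consider the vector field
$$V_t=-(f'-f)\,\frac{\overline{\partial f^t}}{|\partial f^t|^2},$$
where $\partial f^t$ is the vector of holomorphic partial derivatives. Its flow carries the zero sets $Z(f^t)$ to one another.

On $Z(f^t)$, this field is unchanged when $f$ and $f'$ are multiplied by the same nonvanishing holomorphic function. Near a point $w\in Z(f^t)\cap B_{90T}$ we may therefore compute it with $f_w$ and $f'_w$. On $B_1$ we have $\|f'_w-f_w\|_{C^2}\le C\delta$ and $\|f^t_w\|_{C^2}\le CM$, and also $|df^t_w(0)|\ge1/(2M)$. Hence $|V_t|\le CM\delta$, and the derivative of $V_t$ along $Z(f^t)$ is at most $CM^3\delta$.

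So the flow transports paths in $B_{50T}$ from $Z(f)$ to $Z(f')$ and back. It moves points by at most $CM\delta$, and changes lengths by a factor $1+O(M^3\delta)$. Only paths of length at most $30T$ starting in $B_{7T}$ matter for (G2), and these stay in $B_{40T}$. Thus (G2) holds when $T$ is large and $d$ is large given $T$. Condition (G1) follows in the same way from Lemma 2.4(3).

For (G3), note that $\mathcal U(\delta)$ is a normal family on $B_{100T}$. By Cauchy's estimates, every locally uniform limit $\tilde f$ of its members satisfies
$$\sum_{j\le 2n}|\partial_v^j\tilde f_w(0)|\ge M^{-1}-C\delta>0\qquad\text{on }B_{90T}.$$
So $\tilde f$ does not vanish identically on any segment of that ball.

Now consider all paths in zero sets of members of $\mathcal U(\delta)$ that start in $B_{6T}$ and whose endpoints are at a distance between $T/2$ and $2T$. Suppose the ratio of length to distance could tend to $1$. The Montel and Arzelà–Ascoli theorems would then produce a limit $\tilde f$ vanishing on a segment. So the ratio is at least $1+2\eta$, for some $\eta>0$ independent of $d$. This gives (G3) for large $d$. ∎

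Let $\mathcal N$ be a maximal $T$-separated subset of $X$. Two points of $\mathcal N$ are *adjacent* if their distance is at most $5T$. For large $d$, any ball of radius $1000T$ contains a number of points of $\mathcal N$ bounded in terms of $n$ only.

**Lemma 2.7.** *Let $p>0$. If $T$ is large, then for all large $d$ and all $\Xi\subset\mathcal N$, the probability that all points of $\Xi$ are bad is at most $p^{|\Xi|}$.*

*Proof.* For each $x\in\mathcal N$ write $s=a_x+b_x$, where $a_x=\pi^{n/2}\Pi(\mathbf 1_{B(x,300T)}W)$. We identify these two holomorphic sections with their representatives in the chart at $x$. Define
$$E_1(x)=\{a_x\notin\mathcal U(\delta/2)\},\qquad E_2(x)=\{\|b_x\|_T\ge\delta/4\}.$$
By Lemma 2.6, if $x$ is bad then one of these events occurs.

Assume first that $\Xi$ is $600T$-separated. The sections $b_x$, restricted to the disjoint balls $B(x,102T)$ for $x\in\Xi$, together form $AW$ for an integral operator $A$ on $L^2(X,L^d)$. By Proposition 2.1, the kernel of $A$ is at most $Ce^{-c\operatorname{dist}}\mathbf 1_{\operatorname{dist}\ge T}$. Balls of radius $t$ have volume at most $Ct^{2n}$. So the Schur test and a direct integration give
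$$\|A\|^2\le\kappa,\qquad\|A\|_{\rm HS}^2\le\kappa|\Xi|,\qquad\text{where }\kappa=C'e^{-c'T}.$$
If $\lambda_j$ are the eigenvalues of $AA^*$, then
$$\mathbb E\,e^{\|AW\|^2/(2\kappa)}=\prod_j\Big(1-\frac{\lambda_j}{2\kappa}\Big)^{-1}\le e^{|\Xi|}.$$
By the mean value inequality, $\bigcap_{x\in\Xi}E_2(x)$ implies $\|AW\|^2\ge c\delta^2|\Xi|$. This intersection thus has probability at most $\exp\big(|\Xi|(1-c\delta^2/\kappa)\big)$. Note that $\delta^2/\kappa\to\infty$ as $T\to\infty$.

The events $E_1(x)$, $x\in\Xi$, are independent, and
$$\mathbb P[E_1(x)]\le\mathbb P[s^x\notin\mathcal U(\delta/4)]+\mathbb P[E_2(x)].$$
Since $\mathcal U(\delta/4)$ is open, convergence in law bounds the first term by $\mathbb P[F\notin\mathcal A]+o(1)$ as $d\to\infty$, uniformly in $x$.

Consequently, given $q\in(0,1)$, we can choose $T$ and then $d$ so large that $\bigcap_{x\in\Xi} E_i(x)$ has probability at most $q^{|\Xi|}$, for $i=1,2$ and every $600T$-separated $\Xi$.

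A general $\Xi$ has a $600T$-separated subset with at least $c_n|\Xi|$ points. If they are all bad, at least half of them satisfy the same $E_i$. This has probability at most $(4q^{c_n/2})^{|\Xi|}$, and we take $q$ small. ∎

Set $N=d^{1/(8n)}$. The global structure is provided by the next statement.

**Proposition 2.8.** *There are $T$ and $\eta$ such that, for all large $d$, with probability at least $1-e^{-N}$, every connected set $S\subset\mathcal N$ contains at most $\varepsilon|S|+N$ bad points.*

*Proof.* There are at most $Cd^nC_n^k$ connected sets of size $k$, and each has $2^k$ subsets. By Lemma 2.7, the probability of failure is at most $Cd^n\sum_k(2C_n)^kp^{\varepsilon k+N}$. Choose $p\le e^{-2}$ with $2C_np^\varepsilon\le\frac12$. ∎

## 3 Local control of the chemical distance

### 3.1 Two deterministic lemmas

The first lemma plays the role of the boundary-length inequality of [Ve, Section 3].

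**Lemma 3.1.** *Let $Z$ be a closed smooth complex hypersurface of $B_{R+1}$. If $y$ and $y'$ lie in the same component of $Z\cap B_R$, then*
$$\operatorname{chem}_Z(y,y')\le C_n\operatorname{Vol}(Z).$$

*Proof.* Fix $a\in Z\cap B_R$. Let $\varrho=\operatorname{chem}_Z(a,\cdot)$ and $V(t)=\operatorname{Vol}\{\varrho<t\}$ for $t\le\frac12$. Complex submanifolds are minimal, so $\Delta_Z|z-a|^2=4(n-1)$. Integrate this identity against a Lipschitz cutoff function of $\varrho$, and use $|z-a|\le\varrho$ and $|\nabla\varrho|\le1$. We obtain
$$(2n-2)V(t)\le tV'(t)\quad\text{for almost every }t.$$
Thus $V(t)/t^{2n-2}$ is nondecreasing, and $V(\frac12)\ge c_n$.

In the component of $y$, take a maximal set that is $1$-separated for $\operatorname{chem}_Z$. It has at most $\operatorname{Vol}(Z)/c_n$ points. The open chemical unit balls about these points cover the component. As the component is connected, a chain of these balls joins $y$ to $y'$. ∎

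The second lemma says that a regular zero set has only one component near the origin. It fails for $n=1$.

**Lemma 3.2.** *There is $R_0=R_0(n)$ with the following property. If $R\ge R_0$ and $f$ is $e^R$-regular on $B_{4R}$, then $Z(f)\cap B_R$ is contained in one component of $Z(f)\cap B_{4R}$.*

Its proof is given at the end of Section 4.

### 3.2 Moments of the chemical distance near a point

In [Ve] the moments of the boundary length come from the Kac–Rice formula. For holomorphic functions, Jensen's formula gives more.

**Lemma 3.3.** *There are $c,C>0$ such that $\mathbb E\exp\big(c\operatorname{Vol}(Z\cap B(x,1))\big)\le C$, for all $x\in X$ and all large $d$. The same holds for $Z(F)$.*

*Proof.* Jensen's formula in $\mathbb C^n$ gives
$$\operatorname{Vol}(Z(f)\cap B_2)\le C\Big(\log\sup_{B_4}|f|-\log|f(0)|\Big).$$
For $f=s^x$ or $f=F$, both $\mathbb E\sup_{B_4}|f|$ and $\mathbb E|f(0)|^{-1}$ are bounded, by Proposition 2.1(2) and the mean value inequality. The Cauchy–Schwarz inequality concludes. ∎

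For the rest of this section, $Z=Z(F)$. For $w\in\mathbb C^n$, let $w^*$ be a point of $Z$ nearest to $w$, with ties broken lexicographically. Put
$$\tau(w,w')=\operatorname{chem}_Z(w^*,w'^*).$$
This is a stationary random pseudometric, which extends $\operatorname{chem}_Z$.

**Proposition 3.4.** *There is a stationary family of random variables $D(w)$, with all moments finite, such that the following holds. If $|w'-w|\le1$, then any point of $Z$ nearest to $w$ and any point of $Z$ nearest to $w'$ are at chemical distance at most $D(w)$. Consequently, for every $k\ge1$,*
$$\|\tau(w,w')\|_{L^k}\le C_k(1+|w-w'|).\tag{3.1}$$

*Proof.* Let $R(w)$ be the least integer $R\ge R_0$ such that $F$ is $e^R$-regular on $B(w,4R)$. By Lemma 2.3, it has an exponential tail. By Lemma 2.4(3), after increasing $R_0$, all the nearest points in question lie in $B(w,R(w))$. By Lemmas 3.2 and 3.1, applied to $F_w$, we can take
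$$D(w)=C_n\operatorname{Vol}\big(Z\cap B(w,4R(w)+1)\big).$$
Lemma 3.3 gives $\|\operatorname{Vol}(Z\cap B_R)\|_{L^k}\le C_kR^{2n}$. Summing over the values of $R(w)$ and using the Cauchy–Schwarz inequality, we see that $D(w)$ has all moments. The triangle inequality along the segment $[w,w']$ gives (3.1). ∎

### 3.3 The flat model

*Proof of Theorem 1.6.* **Existence of the constant.** Let $e_1$ be the first basis vector. The map $F\mapsto F_{e_1}$ preserves the law of $F$. It is mixing, because the covariance of $F(z)$ and $F_{ke_1}(z')$ tends to $0$ as $k\to\infty$.

Kingman's subadditive ergodic theorem [Ki], applied to $\tau(je_1,ke_1)$, shows that $\tau(0,ke_1)/k$ converges almost surely to a constant $\mu$. By (3.1) it also converges in $L^2$. Since $\tau(w,w')\ge|w^*-w'^*|$, we have $\mu\ge1$.

Changing the rule for ties changes $\tau(w,w')$ by at most $D(w)+D(w')$. So invariance under translations and $U(n)$ gives
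$$\sup_{w,w'\in B_{2T}}\big\|\tau(w,w')-\mu|w-w'|\big\|_{L^2}=o(T).\tag{3.2}$$

**Uniformity.** For $w\in B_T$ and $1\le2^j\le T$, let $w_j$ be a nearest point of the lattice $2^jn^{-1}\mathbb Z^{2n}$. Then $|w-w_j|\le2^j$, and the pair $(w_j,w_{j+1})$ takes at most $C(T/2^j)^{2n}$ values. By Proposition 3.4 with $k=4n$,
$$\Big\|\sup_{w\in B_T}\tau(w,w_0)\Big\|_{L^{4n}}\le C\sqrt T,\qquad\Big\|\sup_{w\in B_T}\tau(w_j,w_{j+1})\Big\|_{L^{4n}}\le C\sqrt{2^jT}.$$
Fix $\rho\in(0,1)$, and choose $J$ with $2^J\le\rho T<2^{J+1}$. Summing over $j<J$, we find that $\sup_w\tau(w,w_J)$ has $L^2$ norm at most $C\sqrt\rho\,T$. The number of points $w_J$ is bounded in terms of $\rho$. Applying (3.2) to them, and then letting $\rho\to0$, we obtain
$$\Big\|\sup_{w,w'\in B_T}\big|\tau(w,w')-\mu|w-w'|\big|\Big\|_{L^2}=o(T).\tag{3.3}$$
This is the required convergence.

**The upper bound on $\mu$.** Let $P_z$ be the orthogonal projection onto the tangent space of $Z$ at $z$. By invariance under translations and $U(n)$, there is $\iota\in(0,\infty)$ such that
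$$\mathbb E\int_Z\Phi(z,P_z)=\iota\int_{\mathbb C^n}\mathbb E\,\Phi(z,P)\,dz\tag{3.4}$$
for every continuous compactly supported $\Phi$. Here $P$ is the projection onto a uniformly random complex hyperplane. We have $\mathbb EP=\frac{n-1}n\,\mathrm{Id}$. The variable $|Pe_1|^2$ has law $\mathrm{Beta}(n-1,1)$, so $\mathbb E|Pe_1|=\frac{2n-2}{2n-1}$.

Take a smooth nonzero function $\psi\ge0$ supported in $B_1$, and let $V(z)=\psi(z)z$. The function $u=\tau(0,\cdot)$ satisfies $|\nabla u|\le1$ on $Z$. Since $Z$ is minimal, the first variation formula gives
$$-\int_Z\frac{u(z)}T\operatorname{tr}\big(P_z\,DV(z/T)\big)=\int_Z\langle\nabla u,V(z/T)\rangle\le\int_Z|P_zV(z/T)| .$$
Take expectations and divide by $\iota T^{2n}$. By (3.3) and the $L^2$ bound on $\operatorname{Vol}(Z\cap B_T)$, replacing $u(z)$ by $\mu|z|$ causes an error that tends to $0$. Then (3.4) yields
$$-\mu\,\frac{n-1}n\int|z|\operatorname{div}V\,dz\le\frac{2n-2}{2n-1}\int|z|\psi\,dz .$$
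Since $-\int|z|\operatorname{div}V\,dz=\int|z|\psi\,dz$, we conclude that $\mu\le\frac{2n}{2n-1}$. ∎

## 4 Proof of the main theorem

*Proof of Theorem 1.4.* Fix a small $\varepsilon>0$, and take $T$ and $\eta$ from Proposition 2.8. Below, $C$ depends only on $n$, and $d$ is large given $T$.

We work on the event of Proposition 2.8. We also require $\operatorname{Vol}(Z\cap B(x,1))\le N$ for every $x$ in a fixed maximal $1$-separated subset of $X$. By Lemma 3.3, the two conditions hold together with probability at least $1-e^{-cN}$ for some $c>0$.

**Step 1: the bad regions.** Consider the union of the closed balls $\overline B(x,T)$ over the bad points $x\in\mathcal N$. Let $K$ be one of its components, and let $|K|$ be the number of balls forming it. Their centres form a connected set of bad points, so $|K|\le2N$. Thus $K$ has diameter at most $CTN=o(\sqrt d)$, and lies well inside a chart.

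Let $\hat K$ be the union of $K$ and the bounded components of its complement in that chart. It also has diameter at most $CTN$. We have $\partial\hat K\subset K$, and $\partial\hat K$ is connected, because the outer boundary of a compact connected subset of $\mathbb R^{2n}$ is connected. Two sets $\hat K$ are nested or disjoint. We keep only the maximal ones, and let $Y$ be the complement of the union of their interiors.

Every point of $Y$ is a limit of points outside all bad balls. So it is within distance $T$ of a good point of $\mathcal N$. For $y\in Y$, let $y^*$ be a nearest point of $Z$. By (G1) and (G2),
$$\operatorname{chem}_Z(y^*,y'^*)\le\mu\operatorname{dist}(y,y')+5\varepsilon T\qquad\text{if }y,y'\in Y\text{ and }\operatorname{dist}(y,y')\le2T.\tag{4.1}$$
The connected set $\partial\hat K\subset Y$ is covered by $|K|$ closed balls of radius $T$. Any two of its points are therefore joined within it by at most $|K|$ steps, each of size at most $2T$. Hence
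$$\operatorname{chem}_Z(y^*,y'^*)\le7T|K|\qquad\text{for }y,y'\in\partial\hat K.\tag{4.2}$$
By (G1), every point of $X$ is within distance $CTN$ of $Z$.

**Step 2: reaching the global structure.** Let $y\in Z$ lie in the interior of some $\hat K$. A chart contains no compact complex hypersurface, by the maximum principle. So a path in $Z\cap\hat K$ joins $y$ to $\partial\hat K$. Apply Lemma 3.1 in the chart at $y$, with radius $CTN$. The volume of $Z$ in that ball is at most $C(TN)^{2n}N$. So $y$ is within chemical distance $CT^{2n}N^{2n+1}$ of $Z\cap Y$.

**Step 3: the upper bound.** Let $y,y'\in Z\cap Y$, and let $\gamma$ be a minimizing geodesic of $X$ between them, of length $\Lambda$. Follow $\gamma$. Each time it meets a new set $\hat K$, jump to its last point in that set. This decomposes the journey into $J$ jumps, across distinct sets $\hat K_1,\dots,\hat K_J$, and at most $J+1$ arcs contained in $Y$. Each jump has both ends in the corresponding $\partial\hat K_i$.

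Cut an arc of length $\lambda$ into at most $\lambda/T+1$ pieces of length at most $T$, and apply (4.1) to each piece. Apply (4.2) to the jumps. With $b=\sum_i|K_i|\ge J$, we get
$$\operatorname{chem}_Z(y,y')\le(\mu+5\varepsilon)\Lambda+CT(b+1).$$

There are at most $C(\Lambda/T+1)$ points of $\mathcal N$ within distance $T$ of $\gamma$. Together with the centres of the balls forming the $K_i$, they make up a connected subset of $\mathcal N$. Proposition 2.8 gives
$$b\le\varepsilon\big(C(\Lambda/T+1)+b\big)+N,$$
so $b\le C\varepsilon\Lambda/T+CN$. With Step 2, this shows that for all $y,y'\in Z$,
$$\operatorname{chem}_Z(y,y')\le(\mu+C\varepsilon)\operatorname{dist}(y,y')+CT^{2n}N^{2n+1}.\tag{4.3}$$

**Step 4: the lower bound.** Let $\Gamma$ be a path in $Z$ from $y$ to $y'$. Put $y_0=y$. As long as $\operatorname{dist}(y_i,y')>T$, let $y_{i+1}$ be the last point of $\Gamma$ in $\overline B(y_i,T)$. The points obtained are $T$-separated, and consecutive ones are at distance exactly $T$. The construction stops at some $y_k$, with $(k+1)T\ge\operatorname{dist}(y,y')$.

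Choose $x_i\in\mathcal N$ within distance $T$ of $y_i$. The $x_i$ form a connected set, and each point of $\mathcal N$ is chosen at most $C$ times. By Proposition 2.8, the point $x_i$ is bad for at most $C(\varepsilon k+N)$ indices $i$.

The part of $\Gamma$ between $y_i$ and $y_{i+1}$ always has length at least $T$. If $x_i$ is good, (G2) and (G3) show that its length is at least $\nu T$, where
$$\nu=\max(\mu-\varepsilon,\,1+\eta)\le2.$$
Summing over $i$ gives
$$\operatorname{chem}_Z(y,y')\ge\big(\nu-C\varepsilon(\nu-1)\big)\operatorname{dist}(y,y')-CTN.\tag{4.4}$$

**Step 5: conclusion.** Return to the metric $g$ by dividing all lengths by $\sqrt d$. Since $N^{2n+1}\le d^{5/16}$, the additive errors tend to $0$. By (4.3) and (4.4),
$$\sup_{y,y'\in Z}\big|\operatorname{chem}_Z(y,y')-\mu\operatorname{dist}(y,y')\big|\le C\varepsilon\operatorname{diam}X+o(1).$$
Step 1 shows that $Z$ is $o(1)$-dense in $X$. As $\varepsilon$ is arbitrary, this proves the theorem apart from the strict inequality $\mu>1$.

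For that inequality, fix one value of $\varepsilon$ with $C\varepsilon\le\frac12$ in (4.4), and the corresponding $\eta>0$. With probability tending to one,
$$\operatorname{chem}_Z\ge(1+\eta/2)\operatorname{dist}-o(1)\quad\text{on }Z\times Z.$$
Compare this with the convergence just proved, at two points of $Z$ whose distance is at least $\frac12\operatorname{diam}X$. We obtain $\mu\ge1+\eta/2$. ∎

We finish with the connectivity lemma.

*Proof of Lemma 3.2.* The idea is to extend the indicator function of a component to a function $U$ that is almost holomorphic in one variable. Then $U(U-1)/f$ is almost holomorphic and very small on a large circle, so it is very small inside. This forces $U$ to stay near $0$ or to stay near $1$.

Put $M=e^R$. Constants in $O(R)$ depend only on $n$. Write $z=(z_1,z')$ and $z'=(z_2,z'')$, and let $\bar\partial_j=\partial/\partial\bar z_j$.

**A smooth extension.** Let $\mathcal C$ be a component of $Z(f)\cap B_{4R}$. Set
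$$Z_1=\mathcal C\cap B_{4R-2},\qquad Z_0=(Z(f)\setminus\mathcal C)\cap B_{4R-2}.$$
By Lemma 2.4(1), these sets are at distance at least $M^{-3}$ from each other. So there is a smooth function $u:\mathbb C^n\to[0,1]$, with $|\nabla u|\le CM^3$, that equals $j$ within distance $2M^{-4}$ of $Z_j$ for $j=0,1$.

By Lemma 2.4(2), $u$ is identically $0$ or $1$ near any $z\in B_{4R-3}$ with $|f(z)|e^{-|z|^2/2}\le M^{-6}$. Hence the functions
$$\alpha_0=\frac{u(u-1)}f,\qquad\alpha_1=\frac{\bar\partial_1u}f,\qquad\alpha_2=\frac{\bar\partial_2u}f$$
are smooth on $B_{4R-3}$, and satisfy
$$|\alpha_j(z)|\le e^{O(R)-|z|^2/2},\qquad\bar\partial_2\alpha_1=\bar\partial_1\alpha_2.\tag{4.5}$$

**Correcting the extension.** Let $\chi$ be a smooth function on $\mathbb C$, with values in $[0,1]$ and bounded gradient. We take it equal to $1$ for $|w|\le2R$ and to $0$ for $|w|\ge2R+1$. On the set
$$\Omega=\{|z_1|\le R,\ |z_2|\le2R,\ |z''|\le R\}$$
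define
$$\beta(z)=\frac1\pi\int_{\mathbb C}\frac{\chi(w)\,\alpha_1(w,z')}{z_1-w}\,dA(w),\qquad E(z)=\frac1\pi\int_{\mathbb C}\frac{\partial_{\bar w}\chi(w)\,\alpha_2(w,z')}{z_1-w}\,dA(w).$$
The points $(w,z')$ involved have norm at most $3R+1$, so these functions are well defined and smooth. By (4.5) and the Cauchy–Pompeiu formula applied to $w\mapsto\chi(w)\alpha_2(w,z')$, we have
$$\bar\partial_2\beta=\alpha_2-E.$$
The function $\partial_{\bar w}\chi$ is supported in $\{|w|\ge2R\}$. So on $\Omega$,
$$|\beta|\le e^{O(R)-|z'|^2/2},\qquad|E|\le e^{O(R)-2R^2},\qquad|f|\le e^{R+R^2/2+|z'|^2/2}.\tag{4.6}$$

Now put
$$U=u-f\beta,\qquad G=\alpha_0-(2u-1)\beta+f\beta^2.$$
Then $U=u$ on $Z(f)$, and
$$U(U-1)=fG,\qquad\bar\partial_2U=fE.$$
Differentiating the first identity gives $\bar\partial_2G=(2U-1)E$ off $Z(f)$, and hence on all of $\Omega$ by continuity.

**The maximum principle.** By (4.5) and (4.6), on $\Omega$ we have
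$$|U|\le e^{O(R)+R^2/2},\qquad|G|\le e^{O(R)+R^2/2-|z'|^2/2}.$$
Thus $|G|\le e^{O(R)-3R^2/2}$ when $|z_2|=2R$. The same bound holds for $|\bar\partial_2G|$ throughout $\Omega$. The Cauchy–Pompeiu formula in the disc $\{|z_2|\le2R\}$ therefore gives $|G|\le e^{O(R)-3R^2/2}$ on $B_R$. Since $|f|\le e^{R+R^2/2}$ there,
$$|U(U-1)|\le e^{O(R)-R^2}<\tfrac14\qquad\text{on }B_R,$$
provided $R$ is large.

On the line $\operatorname{Re}U=\frac12$ one has $|U(U-1)|\ge\frac14$. So the connected set $U(B_R)$ avoids this line, and cannot contain both $0$ and $1$. It follows that $Z(f)\cap B_R$ is either contained in $\mathcal C$ or disjoint from it. ∎
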